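\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tham}{\mathfrak{t}_{\mathrm{ham}}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\slope}{sl}

\title[Fixed points of non-Hamiltonian torus actions]{Classification of the fixed points of symplectic non-Hamiltonian torus actions}
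\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every torus and in every dimension, we determine which representations occur at a fixed point of a symplectic non-Hamiltonian action on a closed connected manifold, and which of them occur when the fixed set is finite. For circle actions with finite fixed set, nonzero coprime weights $w_1,\dots,w_n$ occur if and only if $n\ge 3$, the positive weights add up to at least $2$, and the negative weights add up to at most $-2$. We also construct $T^{n-2}$ actions on $2n$-manifolds with finite nonempty fixed set and no Hamiltonian subcircle; the rank $n-2$ is optimal. The main tool is a Delzant-type existence theorem, which produces a closed non-Hamiltonian space from a periodic unbounded Delzant polyhedron.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let a torus $T$, with Lie algebra $\ft$, act effectively on a closed connected symplectic manifold $(M^{2n},\omega)$, preserving $\omega$. We call $M$ a \textbf{$T$-space}, and we call $n-\dim T$ its \textbf{complexity}. Every $\xi\in\ft$ gives a closed one-form $\iota_{\xi_M}\omega$, and we set
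\begin{equation*}
\tham:=\{\xi\in\ft \mid \iota_{\xi_M}\omega \text{ is exact}\}.
\end{equation*}
The space is \textbf{Hamiltonian} if $\tham=\ft$, and \textbf{purely non-Hamiltonian} if $\tham=0$.

A Hamiltonian space has fixed points, and the local data at these points underlie the classification theorems of Delzant~\cite{Del} and Karshon~\cite{Kar}. It is an old question to what extent fixed points force an action to be Hamiltonian. Frankel~\cite{Fra} proved that they do on K\"ahler manifolds. McDuff~\cite{McD} proved the same for circle actions in dimension four, and Kim~\cite{Kim} for actions of complexity one. McDuff's theorem is the starting point of Henigman's classification~\cite{Hen} of non-Hamiltonian circle actions on four-manifolds with discrete group of periods. Henigman and Karshon~\cite{HK} recently restricted the local models of non-Hamiltonian actions of complexity one in all dimensions. For other conditions on the fixed points that force an action to be Hamiltonian, see, e.g.,~\cite{TW,Fel,God,Jan}.

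Much less is known in higher complexity. McDuff~\cite{McD} found a non-Hamiltonian circle action with fixed tori on a six-manifold. Tolman~\cite{Tol} answered a question of McDuff and Salamon by constructing one with exactly $32$ fixed points, and Jang and Tolman~\cite{JT} obtained every even number from $10$ on. These two constructions rest on the Torelli theorem for K3 surfaces, and all of their fixed points have weights $\pm(1,1,-2)$. The published examples with isolated fixed points in higher dimensions are derived from them by taking products. This leaves a wide gap between the obstructions and the examples, already for the following local problem, which precedes any classification.

\begin{problem}\label{problem}
Which representations of $T$ occur at a fixed point of a non-Hamiltonian $T$-space? Which occur in a non-Hamiltonian $T$-space with finitely many fixed points?
\end{problem}

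We solve both parts of Problem~\ref{problem}, for all tori and in all dimensions. An isolated fixed point with isotropy representation $V$ forces the action to be Hamiltonian if and only if the symplectic reduction of $V$ at zero has real dimension at most two (Theorem~\ref{thm_all}). If the fixed set is required to be finite, then exactly one more family of representations is excluded (Theorem~\ref{thm_finite}). The obstructions follow quickly from known results. The content of the theorems is that everything else occurs.

Our strategy is to start from a non-compact toric manifold whose momentum polyhedron lies within bounded vertical distance of a solid paraboloid, and is preserved by a lattice of integral affine maps. Dividing by the lattice makes the momentum map torus-valued. The quotient has a single end, which is a flat bundle of symplectic tori over a cylinder. We show that the monodromy of this end can be cancelled equivariantly, without creating fixed points, as soon as the complexity is at least two. This gives closed spaces (Theorem~\ref{thm_existence}) and reduces Problem~\ref{problem} to combinatorics. There, the difficulty is to prescribe one vertex of the polyhedron without creating a zero weight at any other vertex.

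The quotient by the lattice is the symplectic counterpart of Mumford's degenerations of abelian varieties~\cite{Mum}. Families of complex two-tori with such a degenerate fiber have recently been used to construct compact complex threefolds; see, e.g.,~\cite{Wan}. The use of flat torus bundles over surfaces as a source of symplectic manifolds goes back to Thurston~\cite{Thu}, and the singular fibers with which we cancel the monodromy are modeled on the nodal fibers of elliptic surfaces.

\section{Definitions and main results}
In this section we introduce the invariants that appear in the classification, and state the main results.

Let $V\cong\C^n$ be a faithful unitary representation of $T$. Its weights $\alpha_1,\dots,\alpha_n$ generate the weight lattice in $\ft^*$. We say that $V$ \textbf{occurs} in a $T$-space if it is the isotropy representation at some fixed point.

Let $L(V)\subset\ft^*$ be the largest linear subspace of the cone $\sum_i\R_{\ge0}\alpha_i$, and let $L(V)^0\subset\ft$ be its annihilator. The \textbf{core} $V_0$ of $V$ is the sum of the weight spaces whose weights lie in $L(V)$. Since $L(V)$ is a face of the cone, these weights generate $L(V)$ as a cone. Hence they satisfy a linear relation all of whose coefficients are positive. We set
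\begin{equation*}
d(V):=\dim_\C V_0-\dim L(V).
\end{equation*}
This is the dimension of the cone
\begin{equation}\label{eq_cone}
C(V):=\Big\{m\in\R_{\ge0}^n \ \Big|\ \sum_i m_i\alpha_i=0\Big\},
\end{equation}
and it is half the real dimension of the symplectic reduction of $V$ at zero. We call $V$ \textbf{special} if the weights of its core are
\begin{equation*}
a_1\beta,\ \dots,\ a_r\beta,\ -\beta
\end{equation*}
for some nonzero weight $\beta$ and positive integers $a_1,\dots,a_r$.

\begin{example}\label{ex_circle}
Let $T=S^1$, and assume that no weight is zero. If all the weights have the same sign, then $L(V)=0$ and $d(V)=0$. Otherwise $V_0=V$ and $d(V)=n-1$. In the second case, $V$ is special exactly if its negative weights add up to $-1$ or its positive weights add up to $1$.
\end{example}

The following two theorems solve Problem~\ref{problem}. We prove the obstructions in Section~\ref{sec_obstructions}, and complete the proofs in Section~\ref{sec_weights}.

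\begin{theorem}[Arbitrary fixed sets]\label{thm_all}
Let $V$ be a faithful unitary representation of a torus $T$.
\begin{enumerate}
\item If $V$ occurs in a $T$-space, then $L(V)^0\subset\tham$. If moreover $d(V)\le1$, then the space is Hamiltonian.
\item If $d(V)\ge2$, then $V$ occurs in a $T$-space with $\tham=L(V)^0$.
\end{enumerate}
In particular, $V$ occurs in a non-Hamiltonian $T$-space if and only if $L(V)\ne0$ and $d(V)\ge2$.
\end{theorem}

\begin{theorem}[Finite fixed sets]\label{thm_finite}
A faithful unitary representation $V$ of a torus $T$ occurs in a non-Hamiltonian $T$-space with finitely many fixed points if and only if its weights are nonzero, $d(V)\ge2$, and $V$ is not special.
\end{theorem}

By Example~\ref{ex_circle}, the second theorem takes the following form for circles.

\begin{corollary}
Let $w_1,\dots,w_n$ be nonzero integers with greatest common divisor $1$. They are the weights at a fixed point of a symplectic non-Hamiltonian circle action with isolated fixed points on a closed connected manifold if and only if
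\begin{equation*}
n\ge3,\qquad \sum_{w_i>0}w_i\ge2,\qquad \sum_{w_i<0}w_i\le-2.
\end{equation*}
\end{corollary}

For instance, the weights $(1,1,-c)$ occur in such an action for every $c\ge2$. The weights $(1,1,-1)$ occur in a non-Hamiltonian action, but only in the presence of a fixed component of positive dimension.

Next, we describe the polyhedra from which our spaces are built. Set $g:=n-1$ and $\TT^g:=\R^g/\Z^g$, and write points of $\R^n$ as $(x,y)\in\R^g\times\R$. Let $B$ be a positive definite symmetric $g\times g$ matrix with rational entries, and let $\Lambda\subset\R^g$ be a lattice of rank $g$ with $B\Lambda\subset\Z^g$. Then $\Lambda$ acts on $\R^n$ by
\begin{equation}\label{eq_action}
\lambda\cdot(x,y)=\big(x+\lambda,\ y+\langle B\lambda,x\rangle+\tfrac12\langle B\lambda,\lambda\rangle\big).
\end{equation}
These affine maps have integral linear parts, and they preserve the function
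\begin{equation*}
s:=y-\tfrac12\langle Bx,x\rangle.
\end{equation*}

\begin{definition}
A \textbf{paraboloid} is a $\Lambda$-invariant set $\Delta=\{y\ge\varphi(x)\}$ such that:
\begin{enumerate}
\item $\varphi:\R^g\to\R$ is convex, and is locally a maximum of finitely many affine functions.
\item Near each vertex $p$, the set $\Delta$ agrees with $p+\sum_i\R_{\ge0}\eta_i$ for a basis $\eta_1,\dots,\eta_n$ of $\Z^n$.
\end{enumerate}
A \textbf{$T$-paraboloid} is a paraboloid together with an embedding $T\subset\TT^g$. We then regard $\ft$ as a subspace of $\R^g\times\{0\}$. The \textbf{weights} at the vertex $p$ are the restrictions of $\langle\eta_i,\cdot\rangle$ to $\ft$. The $T$-paraboloid is \textbf{regular} if no vertex has a zero weight.
\end{definition}

The function $\varphi(x)-\frac12\langle Bx,x\rangle$ is $\Lambda$-periodic. Hence the proper faces of $\Delta$ are compact, and they form finitely many $\Lambda$-orbits. We may always replace $\Lambda$ by a sublattice of finite index.

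\begin{theorem}[Existence Theorem]\label{thm_existence}
Let $\Delta\subset\R^n$ be a $T$-paraboloid, with $1\le\dim T\le n-2$. Then there is a purely non-Hamiltonian $T$-space of dimension $2n$ in which every vertex of $\Delta$ gives a fixed point with the same weights. If $\Delta$ is regular, this is a bijection between the $\Lambda$-orbits of vertices and the fixed points.
\end{theorem}

We prove Theorem~\ref{thm_existence} in Section~\ref{sec_construction}. A product of $k$ copies of Tolman's example is a purely non-Hamiltonian $T^k$-space of dimension $6k$ with isolated fixed points. The optimal dimension turns out to be $2k+4$.

\begin{corollary}\label{cor_rank}
Let $k\ge1$. A purely non-Hamiltonian $T^k$-space of dimension $2n$ with finite nonempty fixed set exists if and only if $k\le n-2$. In that case, for every $r\ge1$ there is one with exactly $r\,(n-1)!$ fixed points, at each of which the weights add up to zero.
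\end{corollary}
\begin{proof}
We always have $d(V)\le n-k$, so Theorem~\ref{thm_all} rules out $k\ge n-1$. For $k\le n-2$, choose a $k$-dimensional subtorus of $\TT^{n-1}$ that contains the circle in the direction $(1,2,\dots,n-1)$. The standard paraboloid of Lemma~\ref{lem_standard} is then regular. Replace its lattice by a sublattice of index $r$, and apply Theorem~\ref{thm_existence}.
\end{proof}

\begin{remark}
By localization, these spaces have $c_1c_{n-1}[M]=0$. Godinho, Pelayo and Sabatini~\cite{GPS} proved that for a circle action with isolated fixed points on a closed almost complex $8$-manifold with $c_1c_3[M]=0$, the number of fixed points is divisible by $6$. They asked whether it can equal $6$. The case $n=4$ of Corollary~\ref{cor_rank} shows that it can, and that every positive multiple of $6$ is attained by a symplectic action.
\end{remark}

The same method applies to the topology of orbits. An orbit is \textbf{contractible} if its inclusion into $M$ is null-homotopic.

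\begin{theorem}\label{thm_orbits}
For every $n\ge3$, there are $2n$-dimensional $T^{n-2}$-spaces of the following two kinds:
\begin{enumerate}
\item The action is free, and all orbits are contractible.
\item The fixed set is finite and nonempty, and some orbit is not contractible.
\end{enumerate}
\end{theorem}

Free circle actions with contractible orbits were first constructed by Kotschick~\cite{Kot}. The rank in (1) is optimal, since by~\cite{HK} an action of rank at least $n-1$ with null-homotopic orbit maps is Hamiltonian. Part (2) shows that a symplectic action with null-homotopic orbit maps can have a non-contractible orbit, which was left open in~\cite[Section 1.1]{HK}.

\begin{remark}
Theorems~\ref{thm_all} and~\ref{thm_finite} classify the representations at individual fixed points. We do not determine which lists of representations form the entire fixed point data of a non-Hamiltonian space. For that global question, Theorem~\ref{thm_existence} gives only a sufficient condition.
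\end{remark}

\subsection{Outline}
Section~\ref{sec_prelim} collects the known results that we use, and Section~\ref{sec_obstructions} derives the obstructions from them. In Section~\ref{sec_fillings} we build compact pieces whose boundaries are mapping tori. In Section~\ref{sec_construction} we glue them and prove the Existence Theorem. Section~\ref{sec_blowups} studies blowups of paraboloids, and shows how to keep them regular. In Section~\ref{sec_weights} we use these blowups to prescribe the weights. Section~\ref{sec_orbits} contains the proof of Theorem~\ref{thm_orbits}.

\section{Preliminaries}\label{sec_prelim}
In this section we recall three results on fixed points, and the construction of a toric manifold from an unbounded polyhedron.

\begin{lemma}[McDuff]\label{lem_mcduff}
Let a circle act symplectically on a closed connected manifold $(M,\omega)$, and let $N$ be a component of the fixed set with no negative weights. Then the restriction $H^1(M,\R)\to H^1(N,\R)$ is injective. In particular, the action is Hamiltonian.
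\end{lemma}
\begin{proof}
A small invariant perturbation of $\omega$ does not change the weights, so for the first claim we may assume that $[\omega]$ is rational. By~\cite[Lemmas 1 and 2]{McD}, a non-Hamiltonian action is then generated by a circle-valued Hamiltonian with no local minima. Since $N$ would be a local minimum, the action is Hamiltonian for the perturbed form. The Hamiltonian is a Morse--Bott function with even indices, so $N$ is its only local minimum, and up to homotopy $M$ is obtained from $N$ by attaching cells of dimension at least two. This proves injectivity. The last claim follows, because $\iota_{\xi_M}\omega$ vanishes on $N$.
\end{proof}

\begin{theorem}[Kim~\cite{Kim}; see also~\cite{HK}]\label{thm_kim}
A $T$-space of complexity one that has a fixed point is Hamiltonian.
\end{theorem}

\begin{theorem}[Rigidity of the Todd genus; see~\cite{Li}]\label{thm_todd}
Let a circle act on a closed almost complex $2n$-manifold with isolated fixed points, preserving the almost complex structure. Let $w_{p,1},\dots,w_{p,n}$ be the weights at the fixed point $p$. Then the rational function $\sum_p\prod_i(1-z^{w_{p,i}})^{-1}$ is constant.
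\end{theorem}

Let $\Delta\subset\R^n$ be a paraboloid. For a facet $F$, let $\nu_F\in\Z^n$ be its primitive inward normal, and let $\ell_F$ be the affine function with gradient $\nu_F$ that vanishes on $F$. The last coordinate of $\nu_F$ is positive. At a vertex, the normals of the $n$ facets $F_1,\dots,F_n$ form the basis dual to $\eta_1,\dots,\eta_n$.

The \textbf{toric manifold} $X_\Delta$ is the quotient of $\Delta\times\TT^n$ in which, over each point $\mu$, we divide by the subtorus generated by the normals of the facets through $\mu$; see~\cite{KL}. Over the interior of $\Delta$, its symplectic form is $\sum_j d\mu_j\wedge d\vartheta_j$. Each vertex $p$ gives a Darboux chart
\begin{equation}\label{eq_chart}
z_i=\sqrt{\ell_{F_i}(\mu)/\pi}\ e^{2\pi\sqrt{-1}\,\langle\eta_i,\vartheta\rangle},\qquad i=1,\dots,n,
\end{equation}
defined away from the facets that miss $p$, and these charts cover $X_\Delta$. If an affine map $\mu\mapsto P\mu+b$ with $P\in\mathrm{GL}_n(\Z)$ preserves $\Delta$, then $(\mu,\vartheta)\mapsto(P\mu+b,(P^{t})^{-1}\vartheta)$ permutes the charts. It is therefore a symplectomorphism of $X_\Delta$.

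\section{The obstructions}\label{sec_obstructions}
In this section we prove part (1) of Theorem~\ref{thm_all}, and the necessity of the conditions in Theorem~\ref{thm_finite}. The weights at an isolated fixed point are nonzero, so both statements follow from the next proposition.

\begin{proposition}\label{prop_obstructions}
Suppose that $V$ occurs in a $T$-space $M$. Then $L(V)^0\subset\tham$. The space is Hamiltonian if $d(V)\le1$, and also if $V$ is special and the fixed set is finite.
\end{proposition}
\begin{proof}
Let $V=T_pM$. Since $L(V)$ is a face of a rational cone, there is an integral $\xi\in L(V)^0$ that is positive on all the weights outside $L(V)$. Let $N$ be the component through $p$ of the zero set of $\xi_M$. It is a closed $T$-invariant symplectic submanifold with $T_pN=V_0$. By Lemma~\ref{lem_mcduff}, an element of $\ft$ is Hamiltonian on $M$ as soon as it is Hamiltonian on $N$.

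The kernel of the representation $V_0$ acts trivially on $N$, and its Lie algebra is $L(V)^0$. This proves the first claim, and we may assume that $L(V)\ne0$. The quotient $T_0$ of $T$ by this kernel acts effectively on $N$, with complexity $d(V)\ge1$. If $d(V)=1$, this action is Hamiltonian by Theorem~\ref{thm_kim}.

Suppose that $V$ is special and that the fixed set is finite. Then $T_0$ is a circle that acts on $N$ with isolated fixed points, and with weights $(a_1,\dots,a_r,-1)$ at $p$. We use a standard lowest-order argument (cf.~\cite{Li,Jan}). For a fixed point $q\in N$, let $n_q$ be the number of negative weights, and let $-s_q$ be their sum. The contribution of $q$ in Theorem~\ref{thm_todd} is
\begin{equation*}
(-1)^{n_q}z^{s_q}\prod_i\big(1-z^{|w_{q,i}|}\big)^{-1}.
\end{equation*}
If the action on $N$ were non-Hamiltonian, Lemma~\ref{lem_mcduff} would give $s_q\ge1$ for all $q$. The coefficient of $z$ in the sum would then be $-\#\{q\mid s_q=1\}$. This is nonzero because $s_p=1$, contradicting Theorem~\ref{thm_todd}.
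\end{proof}

\section{Fillings of mapping tori}\label{sec_fillings}
In this section we construct the pieces from which our spaces are glued. Fix a lattice $\Lambda\subset\mathbb{Q}^g$ of rank $g$ and a nontrivial subtorus $T\subset\TT^g$. Set
\begin{equation*}
H:=\Lambda\oplus\Z^g\subset\R^{2g},\qquad A:=\R^{2g}/H,\qquad \omega_A:=\sum_{j=1}^g dx_j\wedge d\theta_j.
\end{equation*}
The form $\omega_A$ takes rational values on $H$. The torus $T$ acts freely on $A$ by translating $\theta$, and accordingly we view $\ft$ as a subspace of $\{0\}\oplus\R^g$. Let $\cG$ be the group of $T$-equivariant symplectomorphisms of $A$. For $\tau\in\cG$ and an interval $I$, consider the symplectic $T$-manifold
\begin{equation*}
E_\tau(I):=(A\times I\times\R)\big/\big((a,s,\psi)\sim(\tau(a),s,\psi+1)\big),\qquad \omega=\omega_A+ds\wedge d\psi.
\end{equation*}

\begin{definition}
A \textbf{filling} of $\tau\in\cG$ is a compact connected symplectic manifold with boundary, with a symplectic $T$ action and an equivariant symplectomorphism from a collar of its boundary to $E_\tau((-\varepsilon,0])$.
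\end{definition}

\begin{lemma}[Gluing]\label{lem_gluing}
Let $W_1,\dots,W_r$ be fillings of $\tau_1,\dots,\tau_r$, and assume that $\tau_1\cdots\tau_r$ lies in the commutator subgroup $[\cG,\cG]$. Then there is a purely non-Hamiltonian $T$-space that is the union of the $W_i$ and of a flat $A$-bundle over a compact surface. The action on this bundle is free.
\end{lemma}
\begin{proof}
Let $\Sigma$ be a compact connected oriented surface with $r$ boundary circles. Near each of them choose oriented collar coordinates $(s,\psi)\in[0,\varepsilon)\times\R/\Z$, and choose an area form $\omega_\Sigma$ that equals $ds\wedge d\psi$ near the boundary. The group $\pi_1(\Sigma)$ has generators $a_j,b_j,c_i$ with the single relation $\prod_j[a_j,b_j]\,c_1\cdots c_r=1$, where $c_i$ goes around the $i$-th boundary circle in the direction of $\psi$. If the genus is large enough, the assumption gives a homomorphism $\pi_1(\Sigma)\to\cG$ with $c_i\mapsto\tau_i$.

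The form $\omega_A+\omega_\Sigma$ and the $T$ action descend from $A\times\widetilde\Sigma$ to the associated flat bundle. Near the $i$-th boundary circle, this bundle is $E_{\tau_i}([0,\varepsilon))$, so we can attach $W_i$ to it. The result is a $T$-space. For $0\ne\xi\in\ft$, the form $\iota_{\xi_M}\omega$ restricts on a fiber $A$ to $-\langle\xi,dx\rangle$, which is not exact.
\end{proof}

Let $U$ be the additive group of symmetric $g\times g$ matrices $C$ with $C\Lambda\subset\Z^g$. The formula
\begin{equation*}
\tau_C(x,\theta):=(x,\theta+Cx)
\end{equation*}
defines a homomorphism $U\to\cG$.

\begin{lemma}\label{lem_paraboloid_filling}
Let $\Delta$ be a $T$-paraboloid with matrix $B$ and lattice $\Lambda$. Then $\tau_B$ has a filling in which every vertex of $\Delta$ gives a fixed point with the same weights. If $\Delta$ is regular, the fixed points correspond bijectively to the $\Lambda$-orbits of vertices.
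\end{lemma}
\begin{proof}
Write $(\theta,\psi)\in\TT^g\times\R/\Z$ for the angle coordinates on $X_\Delta$. By Section~\ref{sec_prelim}, the action~\eqref{eq_action} lifts to a symplectic action on $X_\Delta$, which is given on the angles by
\begin{equation*}
\lambda\cdot(\theta,\psi)=(\theta-\psi B\lambda,\ \psi).
\end{equation*}
It commutes with the action of $\TT^g$. It is free and proper, because it translates $x$. Choose $s_0>\max\big(\varphi(x)-\frac12\langle Bx,x\rangle\big)$, and let
\begin{equation*}
W:=\{s\le s_0\}/\Lambda\subset X_\Delta/\Lambda.
\end{equation*}
This is a compact connected manifold, and a collar of its boundary lies over the interior of $\Delta$. On this collar, lift $\psi$ to $\R$ and set $\theta':=\theta+\psi Bx$. Since $B$ is symmetric,
\begin{equation*}
\sum_j dx_j\wedge d\theta'_j+ds\wedge d\psi=\sum_j dx_j\wedge d\theta_j+dy\wedge d\psi.
\end{equation*}
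In the coordinates $(x,\theta',s,\psi)$, the lattice $\Lambda$ only translates $x$, and $\TT^g$ only translates $\theta'$. The deck transformation $\psi\mapsto\psi+1$ sends $\theta'$ to $\theta'+Bx$. Thus, after shifting $s$, we see that $W$ is a filling of $\tau_B$.

By~\eqref{eq_chart}, the point over a vertex is fixed and has the stated weights. A point over the relative interior of a face is fixed exactly if the directions of that face annihilate $\ft$. If $\Delta$ is regular, this happens only for vertices.
\end{proof}

For $\gamma\in H$ and $c>0$, consider the linear symplectic map
\begin{equation*}
\tau_{c,\gamma}(u):=u+c\,\omega_A(u,\gamma)\,\gamma
\end{equation*}
of $\R^{2g}$. We call it an \textbf{admissible twist} if it preserves $H$ and $\gamma\in\ft^\omega\setminus\ft$, where $\ft^\omega$ is the symplectic complement of $\ft$. An admissible twist fixes $\ft$ pointwise, so it defines an element of $\cG$. After rescaling $c$, we may assume that $\gamma$ is primitive in $H$.

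\begin{lemma}\label{lem_twist_filling}
Let $\tau_{c,\gamma}$ be an admissible twist, with $\gamma$ primitive. Then it has a filling on which $T$ acts with finite stabilizers, and in which the loop $\gamma\in H=\pi_1(A)$ is null-homotopic. If $H\cap(\ft+\R\gamma)=(H\cap\ft)+\Z\gamma$, then the action is free.
\end{lemma}
\begin{proof}
Write $\omega_A(H,\gamma)=b\Z$ with $b>0$. The twist preserves $H$, so $cb\in\Z$. Therefore
\begin{equation*}
\Delta_1:=\Big\{(x,y)\in\R^2\ \Big|\ y\ge mx-\frac{m^2}{2c}\text{ for all } m\in\Z\Big\}
\end{equation*}
is a two-dimensional paraboloid with matrix $(c)$ and lattice $b\Z$. As in the previous proof, $b\Z\times\R/\Z$ acts on the four-manifold $X_{\Delta_1}$.

Choose $\delta\in\R^{2g}$ with $\omega_A(\delta,\gamma)=1$, and let $Y$ be the symplectic complement of the span of $\delta$ and $\gamma$. Write $u=x\delta+\theta\gamma+u'$ with $u'\in Y$, so that $x=\omega_A(u,\gamma)$. This identifies the abelian group
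\begin{equation*}
K:=\{u\in\R^{2g}\mid\omega_A(u,\gamma)\in b\Z\}/\Z\gamma
\end{equation*}
with $b\Z\times\R/\Z\times Y$. Letting $Y$ act on itself by translations, we get a proper symplectic action of $K$ on $X_{\Delta_1}\times Y$. All of its stabilizers lie in the circle $\R\gamma/\Z\gamma$. The subgroup $H/\Z\gamma$ is discrete and cocompact in $K$, and it meets this circle trivially because $\gamma$ is primitive. Hence, for large $s_0$,
\begin{equation*}
W:=(\{s\le s_0\}\times Y)\big/(H/\Z\gamma)
\end{equation*}
is a compact connected symplectic manifold with boundary. In the collar coordinates of the previous proof, $K$ acts by translating $x\delta+\theta'\gamma+u'$, and the monodromy is $\theta'\mapsto\theta'+cx$. So the collar is that of $\tau_{c,\gamma}$.

Since $\omega_A(\ft,\gamma)=0$, the group $\ft$ acts on $W$ through $K$. This action descends to $T=\ft/(H\cap\ft)$, and it is the given one on the collar. If $\exp\xi\in T$ fixes a point, then $\xi\in H+\R\gamma$. As $\gamma\notin\ft$, the claims on the stabilizers follow. Finally, the loop $\gamma$ is an orbit of the circle $\R\gamma/\Z\gamma$, which acts on $W$ with fixed points.
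\end{proof}

\section{Construction of spaces}\label{sec_construction}
In this section we cancel the monodromy $\tau_B$ by admissible twists, and deduce the Existence Theorem. We keep the notation of Section~\ref{sec_fillings}. The assumption on the complexity enters only through the following lemma.

\begin{lemma}\label{lem_generate}
If $\dim T<g$, then for every $C\in U$, the map $\tau_C$ is a product of admissible twists and their inverses.
\end{lemma}
\begin{proof}
For $\gamma\in\Z^g$, denote the matrix $\gamma\gamma^t$ by $\gamma^2$. If $c\gamma^2\in U$, with $c>0$ and $\gamma\notin\ft$, then $\tau_{c\gamma^2}=\tau_{c,(0,\gamma)}$ is an admissible twist. It suffices to show that such elements generate $U$.

We first ignore the condition $\gamma\notin\ft$. After an integral change of the coordinates $x$, and the dual change of $\theta$, we have $\Lambda=\bigoplus_i d_i\Z e_i$, where the $d_i$ are positive rational numbers with $d_{i+1}/d_i\in\Z$. Then $U$ consists of the symmetric matrices with $C_{ij}\in d_i^{-1}\Z$ for $i\le j$. It is generated by its elements $d_i^{-1}e_j^2$ for $i\le j$ and $d_i^{-1}(e_i+e_j)^2$ for $i<j$.

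Now let $c\gamma^2\in U$ with $0\ne\gamma\in\ft$. Since $\dim T<g$, there is $\delta\in\Z^g\setminus\ft$. After replacing $\delta$ by a multiple, both $c\delta^2$ and $c(\gamma\delta^t+\delta\gamma^t)$ lie in $U$. Then $c(\gamma+j\delta)^2\in U$ and $\gamma+j\delta\notin\ft$ for $j=1,2,3$, and
\begin{equation*}
c\gamma^2=3c(\gamma+\delta)^2-3c(\gamma+2\delta)^2+c(\gamma+3\delta)^2.\qedhere
\end{equation*}
\end{proof}

Lemma~\ref{lem_twist_filling} does not provide fillings for the inverses of admissible twists. The next lemma removes the need for them.

\begin{lemma}\label{lem_inverse}
For every admissible twist $\tau$, there are admissible twists $\tau_1,\dots,\tau_r$ such that $\tau\tau_1\cdots\tau_r\in[\cG,\cG]$.
\end{lemma}
\begin{proof}
Let $\tau=\tau_{c,\gamma}$. The subspace $\ft^\omega$ is rational and $\gamma\notin\ft=(\ft^\omega)^\omega$. Hence there is $\delta\in H\cap\ft^\omega$ with $\omega_A(\delta,\gamma)\ne0$. The span $\Pi$ of $\delta$ and $\gamma$ is a rational symplectic plane, with $\ft\subset\Pi^\omega$. In particular, $\Pi\setminus\{0\}\subset\ft^\omega\setminus\ft$.

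Let $S:=\SL(H\cap\Pi)\cong\SL_2(\Z)$ act on $\R^{2g}=\Pi\oplus\Pi^\omega$, trivially on the second summand. It preserves the finite index sublattice $(H\cap\Pi)\oplus(H\cap\Pi^\omega)$ of $H$. Hence the stabilizer $\Gamma$ of $H$ has finite index in $S$. We have $\tau\in\Gamma\subset\cG$.

Consider the transfer homomorphism $S/[S,S]\to\Gamma/[\Gamma,\Gamma]$. It sends the class of $\tau$ to the class of
\begin{equation*}
\rho:=\prod_i\sigma_i\tau^{n_i}\sigma_i^{-1},
\end{equation*}
where the cosets $\Gamma\sigma_i$ represent the cycles of $\tau$ on $\Gamma\backslash S$, and the $n_i$ are the lengths of these cycles. Each factor lies in $\Gamma$ and equals $\tau_{n_ic,\,\sigma_i\gamma}$, so it is an admissible twist. The trivial coset contributes the factor $\tau$, which we put first. Since $S/[S,S]\cong\Z/12$, we have $\rho^{12}\in[\Gamma,\Gamma]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_existence}]
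By Lemma~\ref{lem_inverse}, the products of admissible twists form a subgroup of $\cG/[\cG,\cG]$. Since $\dim T\le n-2<g$, this subgroup contains the class of $\tau_B^{-1}$ by Lemma~\ref{lem_generate}. So there are admissible twists $\tau_1,\dots,\tau_r$ with $\tau_B\tau_1\cdots\tau_r\in[\cG,\cG]$. Apply Lemma~\ref{lem_gluing} to the fillings given by Lemmas~\ref{lem_paraboloid_filling} and~\ref{lem_twist_filling}. The resulting space is purely non-Hamiltonian, and all of its fixed points lie in the filling of $\tau_B$.
\end{proof}

\section{Blowups of paraboloids}\label{sec_blowups}
In this section we describe one paraboloid in each dimension, and an operation that changes the weights at a vertex. The paraboloid comes from the classical triangulation of the unit cube by $g!$ simplices.

\begin{lemma}[The standard paraboloid]\label{lem_standard}
Let $T$ be embedded in $\TT^g$ by the weights $\beta_1,\dots,\beta_g$. There is a $T$-paraboloid with one $\Lambda$-orbit of vertices for each permutation $\sigma$ of $\{1,\dots,g\}$, whose weights are
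\begin{equation*}
\beta_{\sigma(1)},\quad\beta_{\sigma(2)}-\beta_{\sigma(1)},\quad\dots,\quad\beta_{\sigma(g)}-\beta_{\sigma(g-1)},\quad-\beta_{\sigma(g)}.
\end{equation*}
In particular, it is regular if $0,\beta_1,\dots,\beta_g$ are distinct.
\end{lemma}
\begin{proof}
For $u\in\R^g$, put $u_0:=0$. The hyperplanes $u_i-u_j\in\Z$, for $0\le i<j\le g$, cut $\R^g$ into the integer translates of the unimodular simplices
\begin{equation}\label{eq_simplex}
1\ge u_{\sigma(1)}\ge\dots\ge u_{\sigma(g)}\ge0.
\end{equation}
Let $f:\R\to\R$ be the piecewise linear interpolation of $t^2/2$ at the integers, and set $\chi(u):=\sum_{0\le i<j\le g}f(u_i-u_j)$. This function is convex, and its maximal domains of linearity are these simplices. On $\Z^g$ it equals $\frac12\langle B^{-1}m,m\rangle$ for a positive definite rational matrix $B$. Set
\begin{equation*}
\varphi(x):=\max_{m\in\Z^g}\big(\langle m,x\rangle-\chi(m)\big),\qquad\Lambda:=B^{-1}\Z^g.
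\end{equation*}
The substitution $m\mapsto m+B\lambda$ shows that $\Delta=\{y\ge\varphi(x)\}$ is invariant under~\eqref{eq_action}.

By the convexity of $\chi$, for each $x$ the maximum is attained exactly on the vertices of a face of the triangulation, and each maximal simplex arises from exactly one $x$. So the vertices of $\Delta$ correspond to the maximal simplices, on which $\Lambda$ acts by all integer translations. The normals at a vertex of $\Delta$ are the vectors $(-m,1)$, where $m$ runs over the vertices of the simplex. They form a basis of $\Z^n$. The $x$-components of the dual basis are the negatives of the gradients of the barycentric coordinates. For the simplex~\eqref{eq_simplex}, these coordinates are $1-u_{\sigma(1)},\ u_{\sigma(1)}-u_{\sigma(2)},\ \dots,\ u_{\sigma(g)}$, which gives the stated weights.
\end{proof}

From now on, let $n\ge3$. Two distinct facets are \textbf{neighbors} if they meet. If $q$ is a vertex of a facet $F$, we write $\alpha_F(q)$ for the weight at $q$ of the edge that leaves $F$. A paraboloid is \textbf{separated} if each facet is disjoint from its nontrivial $\Lambda$-translates. Every paraboloid becomes separated after passing to a sublattice of finite index.

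Let $F$ and $F'$ be neighbors in a separated $T$-paraboloid $\Delta$. For small $\varepsilon>0$, the set $\Delta\cap\{\ell_F+\ell_{F'}<\varepsilon\}$ is a small neighborhood of the compact face $F\cap F'$, and its $\Lambda$-translates are disjoint. The \textbf{blowup} of $\Delta$ along $F\cap F'$ is obtained by removing all of these translates. It is again a separated $T$-paraboloid, with one new orbit of facets, represented by a facet $E$ with normal $\nu_F+\nu_{F'}$. We keep the names of the old facets. The blowup has the following properties.
\begin{enumerate}
\item[(B1)] Each vertex of $F\cap F'$, with weights $(\alpha_F,\alpha_{F'},\alpha_3,\dots,\alpha_n)$, is replaced by two vertices with weights
\begin{equation*}
(\alpha_F-\alpha_{F'},\alpha_{F'},\alpha_3,\dots,\alpha_n)\quad\text{and}\quad(\alpha_F,\alpha_{F'}-\alpha_F,\alpha_3,\dots,\alpha_n).
\end{equation*}
The same happens at its translates, and all other vertices are unchanged.
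\item[(B2)] The neighbors of $F$ are unchanged, except that $F'$ is replaced by $E$.
\end{enumerate}
The first property follows by dualizing the new bases of normals. The second holds because the nontrivial translates of $F\cap F'$ miss $F$.

We say that a vertex $q$ of $F\cap F'$ \textbf{blocks} the pair $(F,F')$ if $\alpha_F(q)=\alpha_{F'}(q)$. By (B1), the blowup of a regular $T$-paraboloid is regular exactly if no vertex blocks the pair. In complexity two, blocking vertices can be removed by preliminary blowups.

\begin{proposition}\label{prop_subtract}
Suppose that $(\alpha_1,\dots,\alpha_n)$ are the weights at a vertex $p$ of a $T$-paraboloid $\Delta$. Then $(\alpha_1-\alpha_2,\alpha_2,\dots,\alpha_n)$ are the weights at a vertex of a $T$-paraboloid $\Delta'$. If $\dim T=n-2$, $\Delta$ is regular, and $\alpha_1\ne\alpha_2$, then $\Delta'$ can be chosen to be regular.
\end{proposition}
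\begin{proof}
We may assume that $\Delta$ is separated. Let $F$ and $F'$ be the facets through $p$ that correspond to $\alpha_1$ and $\alpha_2$. The first claim follows by blowing up $F\cap F'$. For the second, it suffices to arrange that no vertex blocks $(F,F')$, by blowups that preserve regularity and leave $p$ unchanged.

\emph{Step 1: Slopes.} Choose a linear function $a$ on $\R^n$ that, together with the last coordinate $h$, forms a basis of the annihilator of $\ft$. The \textbf{slope} of a vector $\nu$ with $h(\nu)>0$ is $a(\nu)/h(\nu)$, and the slope $\slope(G)$ of a facet $G$ is that of $\nu_G$. If two vectors have different slopes, then the slope of their sum lies strictly between them.

Let $G_1,\dots,G_n$ be the facets through a vertex $q$. The relation $\sum_i m_i\alpha_{G_i}(q)=0$ holds exactly if the linear function with values $m_i$ on the $\nu_{G_i}$ is a combination of $a$ and $h$. Applying this to $m=(1,-1,0,\dots,0)$, we obtain:
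\begin{quote}
$(\dagger)$ The vertex $q$ blocks $(G_1,G_2)$ if and only if $\slope(G_1)\ne\slope(G_2)$ and each of $G_3,\dots,G_n$ has the same slope as $\nu_{G_1}+\nu_{G_2}$.
\end{quote}
If $\slope(F)=\slope(F')$, we are therefore done. Assume that $\slope(F)<c<\slope(F')$, where $c$ is the slope of $\nu_F+\nu_{F'}$. If $n-2$ facets through $p$ have a common slope strictly between $\slope(F)$ and $\slope(F')$, then they are the facets other than $F$ and $F'$. This common slope is not $c$, by $(\dagger)$ and $\alpha_1\ne\alpha_2$. Our goal is symmetric in $F$ and $F'$. So, after possibly exchanging them and replacing $a$ by $-a$, we may assume:
\begin{quote}
$(*)$ No $n-2$ facets through $p$ have a common slope in $(\slope(F),c\,]$.
\end{quote}

\emph{Step 2: Removing the blocking vertices.} For a neighbor $G$ of $F$ with $\slope(G)>\slope(F)$, let $c(G)$ be the slope of $\nu_F+\nu_G$. Call a blowup \emph{subordinate to $G$} if it preserves regularity and is along a face $F\cap G'$ with
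\begin{equation*}
p\notin G'\qquad\text{and}\qquad\slope(F)<\slope(G')<\slope(G).
\end{equation*}
Such a blowup leaves $p$ and $(*)$ unchanged. By (B2), it replaces the neighbor $G'$ of $F$ by one whose slope lies in $(\slope(F),\slope(G'))$. In particular, it does not change the number $r(G)$ of neighbors of $F$ with slope in $(\slope(F),\slope(G))$.

We claim that if $c(G)\le c$, then after finitely many blowups subordinate to $G$, no vertex blocks $(F,G)$. The case $G=F'$ finishes the proof.

We prove the claim by induction on $r(G)$, simultaneously for all regular separated $T$-paraboloids that satisfy $(*)$. If $r(G)=0$, then no vertex blocks $(F,G)$, by $(\dagger)$. In general, suppose that $q$ blocks $(F,G)$. The other $n-2$ facets through $q$ are neighbors of $F$ with slope $c(G)$. By $(*)$, one of them, say $G'$, misses $p$. We have $r(G')<r(G)$ and $c(G')<c(G)\le c$. By induction, after blowups subordinate to $G'$, no vertex blocks $(F,G')$. We then blow up $F\cap G'$.

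All of these blowups are subordinate to $G$. Those subordinate to $G'$ only remove and create neighbors of $F$ with slope less than $c(G)$. The last one lowers by one the number of neighbors of $F$ with slope equal to $c(G)$. A vertex that blocks $(F,G)$ must lie on such a neighbor. So after repeating this procedure finitely many times, no blocking vertex remains.
\end{proof}

\section{Prescribing the weights}\label{sec_weights}
In this section we finish the proofs of Theorems~\ref{thm_all} and~\ref{thm_finite}. We call a faithful representation $V$ of a nontrivial torus \textbf{balanced} if $L(V)=\ft^*$.

An \textbf{addition} replaces one entry $\alpha_j$ of a list of weights by $\alpha_j+\alpha_i$, where $i\ne j$. It does not change the lattice generated by the list. It takes a relation $\sum_l m_l\alpha_l=0$ to the relation in which $m_i$ is replaced by $m_i-m_j$. Proposition~\ref{prop_subtract} allows us to undo additions.

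If faithful weights $\alpha_1,\dots,\alpha_n$ add up to zero, then their partial sums $\beta_j:=\alpha_1+\dots+\alpha_j$, for $j\le n-1$, embed $T$ in $\TT^{n-1}$. By Lemma~\ref{lem_standard}, the $\alpha_i$ are then the weights at a vertex of the standard paraboloid. This paraboloid is regular if no proper nonempty sublist of the $\alpha_i$ adds up to zero.

\begin{proposition}\label{prop_balanced}
The weights of a balanced representation of dimension $n\ge3$ are the weights at a vertex of a $T$-paraboloid.
\end{proposition}
\begin{proof}
Choose a relation whose coefficients are positive integers with greatest common divisor $1$. By the Euclidean algorithm, a sequence of additions takes it to the relation $(1,\dots,1)$. The resulting list appears in the standard paraboloid. Now undo the additions by Proposition~\ref{prop_subtract}.
\end{proof}

\begin{proposition}\label{prop_regular}
Let $V$ be a balanced representation of dimension $n=\dim T+2$ that has no zero weight and is not special. Then its weights are the weights at a vertex of a regular $T$-paraboloid.
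\end{proposition}
\begin{proof}
By Proposition~\ref{prop_subtract}, it suffices to find a sequence of additions that never creates a zero weight, and that ends with a list whose sum is zero and whose proper nonempty sublists have nonzero sums.

\emph{The case $n=3$.} Up to an overall sign, the weights are $(a,b,-c)$, with $a,b\ge1$, $c\ge2$, and $\gcd(a,b,c)=1$. Modulo $c$, the additions $a\mapsto a+b$ and $b\mapsto b+a$ generate the finite group $\SL_2(\Z/c)$. This group acts transitively on the pairs that generate $\Z/c$. So we can arrange that $(a,b)\equiv(1,-1)$ modulo $c$, with $a$ and $b$ positive. Repeatedly adding $-c$ to $a$ and to $b$, we reach $(1,c-1,-c)$, as required.

\emph{The case $n\ge4$.} Let $R\subset\Z^n$ be the lattice of relations among the weights. It has rank two. The coordinate functions restrict to vectors $v_1,\dots,v_n$ that generate the dual lattice $R^\vee\cong\Z^2$. They lie in an open half-plane, because $V$ is balanced. An addition replaces some $v_i$ by $v_i-v_j$; we call this a \emph{move}. The weight $\alpha_l$ is zero exactly if all the $v_i$ with $i\ne l$ lie on one line.

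Call a configuration \emph{wide} if it lies in an open half-plane and occupies at least three rays. The weights of a wide configuration are nonzero. Suppose that in a wide configuration, some $h\in R$ has $v_i(h)=1$ for all $i$. Then the weights add up to zero. No proper nonempty sublist does so. Otherwise its indicator vector and $h$ would span $R\otimes\R$, and the $v_i$ would take only two values. It therefore suffices to reach such a configuration through wide configurations.

If the initial configuration is not wide, then it occupies two rays, with at least two vectors on each. A move with $v_i$ and $v_j$ on different rays makes it wide.

Now choose a primitive $h\in R$ for which the \emph{heights} $v_i(h)$ are positive. As long as possible, perform moves with $v_j(h)<v_i(h)$ that keep the configuration wide. The sum of the heights decreases, so this process stops. If all the heights are then equal, they are equal to $1$ and we are done.

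Otherwise, let $v_i$ be any vector whose height is not minimal, and let $v_j$ be any vector of smaller height. Replacing $v_i$ by $v_i-v_j$ leaves only two rays. Hence there are exactly three rays, $v_i$ is alone on its ray, and $v_i-v_j$ lies on the ray that contains neither $v_i$ nor $v_j$. In particular, $v_i$ lies on the middle ray, so it is the only vector whose height is not minimal. The other vectors have equal heights, so they take just two values $a$ and $b$. Since $v_i-a\in\R b$ and $v_i-b\in\R a$, we have $v_i=a+b$. It follows that $a,b$ is a basis of $R^\vee$.

Since $n\ge4$, we may assume that $b$ appears at least twice. Put $c:=b-a$, and perform the following three moves on four of the vectors:
\begin{equation*}
(a,\,b,\,b,\,a+b)\to(a,\,c,\,b,\,a+b)\to(a,\,c,\,b,\,2a)\to(a,\,c,\,b,\,2a-c).
\end{equation*}
Then replace each remaining copy of $b$ by $b-a=c$. Let $h'\in R$ be given by $a(h')=c(h')=1$. Every vector that appears is positive on $h'$. After each move the configuration contains $a,c,b$ or $a,c,2a-c$, so it is wide. In the end, every vector takes the value $1$ on $h'$.
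\end{proof}

One representation of complexity three needs a separate construction.

\begin{lemma}\label{lem_semifree}
The weights $(1,1,-1,-1)$ occur in a non-Hamiltonian $S^1$-space with finitely many fixed points.
\end{lemma}
\begin{proof}
Take the standard paraboloid with $(\beta_1,\beta_2)=(1,2)$. Shrink $\Lambda$ so that no facet meets two different translates of one facet, and let $N^6$ be the space given by Theorem~\ref{thm_existence}. Its fixed points have weights $\pm(2,-1,-1)$. By the construction in Lemma~\ref{lem_paraboloid_filling}, each orbit of facets gives an embedded closed invariant symplectic submanifold $D_j\subset N$ of codimension two. Let $\mathcal{O}(D_j)$ be the associated equivariant complex line bundle. Its weight $w_j(q)$ at a fixed point $q$ is the nonzero normal weight of $D_j$ if $q\in D_j$, and is zero otherwise.

Let $p$ be a fixed point with weights $(2,-1,-1)$, and let $D_0$ be the submanifold with $w_0(p)=2$. By the choice of $\Lambda$, each fixed point $q\ne p$ lies on some $D_j$ that misses $p$. Hence there are integers $c_j$ such that
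\begin{equation*}
w(q):=1+\sum_{j\,:\,p\notin D_j}c_jw_j(q)\notin\{0,w_0(q)\}
\end{equation*}
for all $q\ne p$. The same holds at $p$, where $w(p)=1$. The $w(q)$ are the weights of the line bundle $\mathcal{L}$ obtained from $\bigotimes_{p\notin D_j}\mathcal{O}(D_j)^{c_j}$ by twisting with the character of weight one.

The bundle $\mathbb{P}(\mathcal{L}\oplus\C)\to N$ carries an invariant symplectic form with small fibers that restricts to the given form on the zero section. Let $M$ be its equivariant symplectic blowup along the copy of $D_0$ in the zero section; see~\cite{GS,MS} for both constructions. Since $w(q)\ne0$, the projective bundle has finitely many fixed points. Since the two normal weights $w(q)$ and $w_0(q)$ of $D_0$ are distinct, so does $M$.

In the blowup, a pair of normal weights $(u,v)$ is replaced by $(u,v-u)$ and by $(u-v,v)$. At $p$ we have $(u,v)=(1,2)$, which gives a fixed point with weights $(1,1,-1,-1)$. The old weights are sums of new ones, so every fixed point of $M$ still has a negative weight. A Hamiltonian would attain a minimum, so the action is non-Hamiltonian.
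\end{proof}

For $J\subset\{1,\dots,n\}$, let $V_J\subset V$ be the subrepresentation with weights $(\alpha_i)_{i\in J}$, and let $T_J$ be the quotient of $T$ by the kernel of $V_J$. If $V_J$ occurs in a $T_J$-space $M_J$, then $V$ occurs in the $T$-space
\begin{equation}\label{eq_product}
M:=M_J\times\prod_{i\notin J}\mathbb{CP}^1,
\end{equation}
where $T$ rotates the $i$-th sphere with weight $\alpha_i$. An element of $\ft$ is Hamiltonian on $M$ exactly if its image is Hamiltonian on $M_J$.

\begin{proof}[Proof of Theorem~\ref{thm_all}]
Part (1) is contained in Proposition~\ref{prop_obstructions}. For part (2), a product of spheres works if $L(V)=0$. Otherwise, choose $J$ so that $V_J$ is the core of $V$. It is a balanced representation of $T_J$, of dimension $\dim T_J+d(V)\ge\dim T_J+2$. By Proposition~\ref{prop_balanced} and Theorem~\ref{thm_existence}, it occurs in a purely non-Hamiltonian $T_J$-space $M_J$. The space~\eqref{eq_product} then has $\tham=L(V)^0$.
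\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_finite}]
The conditions are necessary by Proposition~\ref{prop_obstructions}. Assume that they hold; then $L(V)\ne0$. The weights are nonzero, so by~\eqref{eq_product} it suffices to find $J$ such that $V_J$ occurs in a non-Hamiltonian $T_J$-space with finitely many fixed points. By Theorem~\ref{thm_existence}, any $V_J$ that satisfies the assumptions of Proposition~\ref{prop_regular} will do.

Suppose that $\dim L(V)\ge2$. The cone $C(V)$ of~\eqref{eq_cone} is a cone over a polytope of dimension $d(V)-1\ge1$. For a two-dimensional face of $C(V)$, let $J$ be the set of coordinates that are positive on its relative interior. The face is $C(V)\cap\R^J$, so $V_J$ is a balanced representation of $T_J$ with $|J|=\dim T_J+2$. We claim that $\dim T_J\ge2$ for some such face. If not, the weights involved in each two-dimensional face lie on a line, and faces that share a ray give the same line. The edge graph of a polytope is connected, so all the weights of the core lie on one line, which is a contradiction. When $\dim T_J\ge2$, the representation $V_J$ is not special, and Proposition~\ref{prop_regular} applies.

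Suppose that $\dim L(V)=1$. We may regard the weights of the core as nonzero integers. There are at least three of them, and both signs appear. Assume first that some three of them have the form $\pm(a,b,-c)$, where $a,b,c$ are positive and $c$ does not divide $\gcd(a,b)$. These three weights form a representation that is not special, and Proposition~\ref{prop_regular} applies.

Assume now that there is no such triple. If the core had only one weight of some sign, that weight would divide all the others, and $V$ would be special. So there are at least two weights of each sign, and each weight divides all those of the opposite sign. Hence the core contains weights $(w,w,-w,-w)$, and Lemma~\ref{lem_semifree} applies.
\end{proof}

\section{Contractibility of orbits}\label{sec_orbits}
In this section we prove Theorem~\ref{thm_orbits}, by making other choices of fillings in Lemma~\ref{lem_gluing}.

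\begin{proof}[Proof of Theorem~\ref{thm_orbits}]
(1) Take $\Lambda=\Z^g$, and let $T\subset\TT^g$ be the product of the first $g-1$ circles. In $H=\Z^g\oplus\Z^g$, set
\begin{equation*}
\delta:=(e_g,0),\qquad\gamma_0:=(0,e_g),\qquad\gamma_j:=(0,e_g+e_j)\quad(1\le j<g).
\end{equation*}
The twists $\tau_{1,\delta}$ and $\tau_{1,\gamma_j}$ are admissible, and by Lemma~\ref{lem_twist_filling} they have fillings with free actions. Since $\omega_A(\delta,\gamma_j)=1$, the product $\tau_{1,\delta}\tau_{1,\gamma_j}$ has trace one on the span of $\delta$ and $\gamma_j$, and it is the identity on the symplectic complement. So it has order six. Apply Lemma~\ref{lem_gluing} to the relation
\begin{equation*}
\prod_{j=0}^{g-1}(\tau_{1,\delta}\tau_{1,\gamma_j})^6=\mathrm{id}.
\end{equation*}
We get a $T$-space $M$ with a free action. In the flat bundle, parallel transport along the paths that define the loops $c_i$ takes the fiber $A$ over the base point identically to a fiber in the collar of each filling. Hence all the $\gamma_j$ lie in the kernel of $\pi_1(A)\to\pi_1(M)$, and so do the differences $(0,e_j)=\gamma_j-\gamma_0$. Thus each circle factor of $T$ has null-homotopic orbits.

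Write $T=S^1\times T'$ and fix $q\in M$. A contraction of the loop $t\mapsto t\cdot q$ deforms the orbit map $(t,t')\mapsto t'\cdot(t\cdot q)$ to the map $(t,t')\mapsto t'\cdot q$. By induction on the number of factors, the orbit map is null-homotopic. The action is free, so the orbit is contractible.

(2) Start with a regular $T$-paraboloid with $\dim T=n-2$, as in Corollary~\ref{cor_rank}. Let $\kappa\in T\subset\cG$ have order two, and let $D\subset\C$ be a disc centered at zero. Then
\begin{equation*}
W_\kappa:=(A\times D)\big/\big((a,z)\sim(\kappa\cdot a,-z)\big)
\end{equation*}
is a filling of $\kappa$ with finite stabilizers. Since $\kappa^2=1$, we may add two copies of $W_\kappa$ to the fillings in the proof of Theorem~\ref{thm_existence}. The resulting space $M$ has a finite nonempty fixed set.

The surface $\Sigma$ has a double cover that is nontrivial over exactly the two new boundary circles. Its pullback to the flat bundle extends to a double cover of $M$, which is $A\times D$ over each copy of $W_\kappa$ and is trivial over the other fillings. The preimage of the orbit of $[a,0]\in W_\kappa$ is $(T\cdot a)\times\{0\}$, which is connected. So the cover is nontrivial over this orbit, and the orbit is not contractible.
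\end{proof}

\end{document}
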